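\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\la}{\boldsymbol{\lambda}}
\newcommand{\Pd}{\mathcal P_d}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\gl}{gl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Projection constants in large degree]{The projection constant for homogeneous polynomials of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ryll and Wojtaszczyk proved that the projection constants of the spaces $\Pd(\ell_2^n)$ of $d$-homogeneous polynomials are bounded in $d$. We determine all finite dimensional complex normed spaces $X$ for which this holds: $\sup_d\la(\Pd(X))<\infty$ if and only if the Kobayashi distance on the unit ball of $X$ is Gromov hyperbolic. Two further equivalent conditions are a doubling inequality for the norm and the boundedness of the Gordon--Lewis constants of $\Pd(X)$. No smoothness or symmetry is assumed. The criterion is satisfied by the trace class and by every finite dimensional subspace of $\mathcal S_p$ or $L_p$, $1\le p<\infty$. A unitarily invariant norm satisfies it exactly when its symmetric gauge does.
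\end{abstract}

\maketitle

\section*{Introduction}

The projection constant $\la(Z)$ of a finite dimensional Banach space $Z$ is the least $c$ such that every Banach space containing $Z$ projects onto $Z$ with norm at most $c$. To compute it, one may fix any isometric embedding of $Z$ into a space $C(T)$ or $\ell_\infty(\Gamma)$ and minimize over the projections of that space \cite[III.B]{Wo}. The Kadets--Snobar theorem gives $\la(Z)\le\sqrt{\dim Z}$. A smaller invariant is the Gordon--Lewis constant $\gl(Z)$ \cite{GL}. It is the least $c$ such that every operator $w\colon Z\to\ell_2$ factors through an $L_1$-space with constant at most $c\,\pi_1(w)$, where $\pi_p$ is the $p$-summing norm.

Spaces are complex unless we say otherwise. Throughout, $X$ is a normed space of dimension $n\ge2$, with unit sphere $S_X$ and open unit ball $B_X$. We write $\Pd(X)$ for the space of $d$-homogeneous polynomials on $X$ with the supremum norm on $S_X$.

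We begin with the cases that motivate our question. The trace class $\mathcal S_1(m)$ is the space $\mathcal P_1(\mathcal L(\ell_2^m))$. Defant, Galicer, Mansilla, Masty{\l}o and Muro \cite{trace} proved that
\[
\la\big(\mathcal S_1(m)\big)=m\int_{\mathcal U_m}|\tr U|\,dU\sim\frac{\sqrt\pi}{2}\,m .
\]
With Zadunaisky \cite{rep} they went on to show that, for each fixed degree, the projection constants of $\Pd(\mathcal L(\ell_2^m))$, $\Pd(\ell_\infty^m)$ and $\Pd(\ell_2^m)$ are all asymptotic to the same multiple of the square root of the dimension as $m\to\infty$.

If instead the space is fixed and the degree grows, the norm of $X$ becomes decisive. Ryll and Wojtaszczyk \cite{RW} discovered that
\begin{equation}\label{RW}
\la\big(\Pd(\ell_2^n)\big)=\frac{\Gamma(n+d)\,\Gamma(1+\frac d2)}{\Gamma(1+d)\,\Gamma(n+\frac d2)}\le 2^{n-1},
\end{equation}
and this was the key to the construction of the polynomials that carry their names. On the other hand, $\Pd(\ell_\infty^2)$ is the space of analytic trigonometric polynomials of degree at most $d$, whence
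\begin{equation}\label{bidisc}
\la\big(\Pd(\ell_\infty^2)\big)\sim\frac4{\pi^2}\log d .
\end{equation}
For $\ell_p^n$ and many other lattices, the estimates in \cite{memoir} determine $\la(\Pd(X))$ up to a factor $C^d$. This does not distinguish between \eqref{RW} and \eqref{bidisc}.

Let us say that $X$ has the \emph{Ryll--Wojtaszczyk property} if $\sup_d\la(\Pd(X))<\infty$. Our purpose is to find all spaces with this property. For $x,v\in X$ put
\[
\delta(x,v):=\max_{|\zeta|\le1}\|x+\zeta v\|-\|x\| .
\]
We call $X$ \emph{$K$-doubling} if
\begin{equation}\label{doubling}
\delta(x,2v)\le K\,\delta(x,v),\qquad x,v\in X,
\end{equation}
and \emph{doubling} if this holds for some $K$. Theorem~\ref{main} states that
\begin{align*}
\sup_d\la\big(\Pd(X)\big)<\infty
&\iff \sup_d\gl\big(\Pd(X)\big)<\infty\iff X\text{ is doubling}\\
&\iff B_X\text{ is Gromov hyperbolic in the Kobayashi distance.}
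\end{align*}

In the non-commutative setting we prove that a unitarily invariant norm is doubling if and only if its restriction to the diagonal matrices is (Theorem~\ref{ideals}). In particular,
\[
\sup_d\la\big(\Pd(\mathcal S_p(m))\big)<\infty\iff p<\infty\qquad(m\ge2,\ 1\le p\le\infty).
\]
For the trace class the supremum is at most $4^{m^2-1}$. When the property fails we obtain a lower bound which has the right order in \eqref{bidisc}; we do not determine the order of growth in general.

Here is the idea of the proof. The formulas above come from Rudin's method \cite{Ru}, in which a projection is averaged over a group of isometries. A general norm has only the scalar isometries, so we average over something else. Every smooth choice of functionals $\xi_y$ with $\xi_y(y)=1$ gives a Cauchy--Fantappi\`e reproducing formula for $\Pd(X)$, in the sense of Leray \cite{Le}. We take $\xi_y$ to be a random convex combination of almost norming functionals. A single kernel of this kind need not decay away from the diagonal. Its expectation does, as one sees by integrating by parts in the random parameters. For the converse we restrict polynomials to an almost flat disc and apply the inequalities of Hardy and Paley, as in the Banach space theory of the disc algebra \cite{Pe,Bo}.

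On the geometric side, the quantity $\delta$ underlies Globevnik's modulus of complex convexity \cite{Gl}. Its sublevel sets replace the polydiscs that McNeal \cite{Mc} used to estimate the Bergman kernel of smooth convex domains of finite type. The passage from \eqref{doubling} to hyperbolicity rests on a theorem of Zimmer \cite{Z2}; a related expansion condition appears in work of Wang and Zimmer \cite{WZ}.

Section~\ref{geometry} contains the geometry of doubling norms. The main theorem is stated and proved in Section~\ref{constants}, which ends with unitarily invariant norms and other examples.

\section{Doubling norms and their geometry}\label{geometry}

\subsection{The disc modulus}
By duality,
\begin{equation}\label{dual}
\|x\|+\delta(x,v)=\max_{\|\xi\|\le1}\big(|\xi(x)|+|\xi(v)|\big).
\end{equation}
The function $\delta(x,\cdot)$ is convex and $1$-Lipschitz, and it vanishes at $0$. Multiplying $x$ or $v$ by a unimodular scalar does not change $\delta(x,v)$, and $\delta(rx,rv)=r\delta(x,v)$ for $r>0$. Taking $x=0$ in \eqref{doubling} shows that $K\ge2$. We write $q:=\log_2K$.

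\begin{lemma}\label{basic}
Let $X$ be $K$-doubling, $x,u,v\in X$ and $R\ge1$. Then
\begin{itemize}
\item[(i)] $R\,\delta(x,v)\le\delta(x,Rv)\le KR^q\,\delta(x,v)$;
\item[(ii)] both $\delta(x,u+v)$ and $\delta(x+u,v)$ are at most $K\big(\delta(x,u)+\delta(x,v)\big)$.
\end{itemize}
In particular, $\delta(y,x-y)\le2K\,\delta(x,y-x)$ for all $x,y$.
\end{lemma}

\begin{proof}
Convexity and iteration of \eqref{doubling} give (i). For $|\zeta|,|\zeta'|\le1$,
\[
\|x+\zeta u+\zeta'v\|\le\tfrac12\|x+2\zeta u\|+\tfrac12\|x+2\zeta'v\|
\le\|x\|+\tfrac K2\big(\delta(x,u)+\delta(x,v)\big).
\]
Since $\|x+u\|\ge2\|x\|-\|x-u\|\ge\|x\|-\delta(x,u)$ and $K/2+1\le K$, this proves (ii). The last statement is the case $u=-v=y-x$.
\end{proof}

To measure the failure of \eqref{doubling} at the scale $1/d$, we define for every $X$
\[
M_d(X):=d\,\max\Big\{|\xi(v)|:\ \|x\|=1,\ \delta(x,v)\le\tfrac1d,\ \|\xi\|\le1,\ |\xi(x)|+|\xi(v)|\ge1\Big\}.
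\]
The choice $v=x/d$ and formula \eqref{dual} show that $1\le M_d(X)\le d+1$.

\begin{lemma}\label{index}
If $X$ is $K$-doubling, then $M_d(X)\le K$ for all $d$. If $M_d(X)\le M$ for all $d$, then $X$ is $4^M$-doubling.
\end{lemma}

\begin{proof}
For $x,v,\xi$ as in the definition, $|\xi(v)|\le|\xi(x)|+2|\xi(v)|-1\le\delta(x,2v)$. This gives the first claim.

For the second let $\|x\|=1$ and $g(r):=\delta(x,rv)$. At a point $r>0$ where the convex function $g$ is differentiable, choose $\xi$ of norm at most one with $|\xi(x)|+r|\xi(v)|=1+g(r)$. By \eqref{dual}, $g'(r)=|\xi(v)|$. Hence $rg'(r)\le1+g(r)$, and $rg'(r)\le M/d$ for every $d$ with $g(r)\le1/d$. In all cases $rg'(r)\le2Mg(r)$. So $r^{-2M}g(r)$ is non-increasing, and $g(2)\le4^Mg(1)$.
\end{proof}

\subsection{Local norms}\label{local}
In this subsection $X$ is $K$-doubling, $0<\eps\le1$ and $N:=n-1$. For each $a\in S_X$ we fix a norming functional $a^*$ and put $H_a:=\ker a^*$. Let $|\cdot|_a$ be the norm on $X$ with closed unit ball $\{v:\delta(a,v)\le\eps\}$. Then $|v|_a\le\|v\|/\eps$, and Lemma~\ref{basic}(i) gives, for $R\ge1$,
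\begin{equation}\label{gauge}
\delta(a,v)\le R\eps\ \Longrightarrow\ |v|_a\le R\ \Longrightarrow\ \delta(a,v)\le KR^q\eps .
\end{equation}
Distances between complex lines are measured by
\[
\rho(a,b):=\min_{|c|=1}\delta(a,cb-a),\qquad a,b\in S_X .
\]

\begin{lemma}\label{quasi}
Let $a,b,x\in S_X$ and $R\ge1$.
\begin{itemize}
\item[(i)] $\rho(b,a)\le2K\rho(a,b)$ and $\rho(a,x)\le3K^3\big(\rho(a,b)+\rho(b,x)\big)$.
\item[(ii)] If $\rho(a,b)\le R\eps$, then $|\cdot|_b\le2KR\,|\cdot|_a$.
\item[(iii)] With $v:=x-a^*(x)a\in H_a$,
\[
1-|a^*(x)|\le\rho(a,x),\qquad \tfrac12\delta(a,v)\le\rho(a,x)\le(K+1)\,\delta(a,v).
\]
\item[(iv)] If unit vectors $a_j$ satisfy $\rho(a_i,a_j)>\eps$ for $i\ne j$, then at most $(1+4KR^2)^{2n}$ of them satisfy $\rho(x,a_j)\le R\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
We are free to multiply any of the unit vectors by a unimodular scalar.

(i) and (ii). Arrange that $\rho(a,b)=\delta(a,b-a)$ and $\rho(b,x)=\delta(b,x-b)$. Lemma~\ref{basic} gives successively
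\begin{align*}
\delta(b,a-b)&\le2K\rho(a,b),\\
\delta(a,x-b)&\le K\big(\delta(b,a-b)+\rho(b,x)\big),\\
\delta(a,x-a)&\le K\big(\rho(a,b)+\delta(a,x-b)\big),
\end{align*}
and (i) follows. In (ii), $|h|_a\le1$ implies $\delta(b,h)\le K(R+1)\eps$, and \eqref{gauge} applies.

(iii) First arrange that $\rho(a,x)=\delta(a,x-a)$. Then $|1-a^*(x)|\le\rho(a,x)$ by \eqref{dual}. As $\|v-(x-a)\|=|1-a^*(x)|$, the first two inequalities follow. For the last one arrange instead that $s:=a^*(x)\ge0$, and put $r:=\max\{s,\frac12\}$. By \eqref{dual},
\[
1=\|sa+v\|\le r+\delta(ra,v)=r+r\,\delta(a,v/r)\le r+rK\delta(a,v).
\]
Thus $1-s\le(1-r)/r\le K\delta(a,v)$, and it remains to use $\delta(a,x-a)\le\delta(a,v)+1-s$.

(iv) Arrange that $|a_j-x|_x\le R$ for the points in question. For two of them, (ii) gives $1<|a_i-a_j|_{a_j}\le2KR\,|a_i-a_j|_x$. Now compare volumes in $\mathbb R^{2n}$.
\end{proof}

On $H_a$ the local norm is controlled by $N$ almost norming functionals. Put
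\[
\mathcal C_a:=\{\eta\in X^*:\ \|\eta\|\le1,\ |\eta(a)|\ge1-\eps\}.
\]

\begin{lemma}\label{cap}
Every $\eta\in\mathcal C_a$ satisfies $|\eta(v)|\le2\eps|v|_a$ for all $v\in X$. Moreover, there are $\eta_1,\dots,\eta_N\in\mathcal C_a$ such that
\[
\max_i|\eta_i(v)|\ge\frac\eps N\,|v|_a,\qquad v\in H_a .
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{dual}. Let $v\in H_a$ with $|v|_a=1$. Choose $\xi$ with $\|\xi\|\le1$, $\xi(a)=1-s\ge0$ and $|\xi(v)|=s+\eps$. Then
\[
\eta:=a^*+\frac{\eps}{s+\eps}(\xi-a^*)
\]
belongs to $\mathcal C_a$, and $|\eta(v)|=\eps$. In particular, the restrictions to $H_a$ of the elements of $\mathcal C_a$ span $H_a^*$. Choose $N$ of them whose determinant has maximal modulus. By Cramer's rule each $\eta\in\mathcal C_a$ is, on $H_a$, a combination of these with coefficients of modulus at most one.
\end{proof}

\subsection{Gromov hyperbolicity}
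A geodesic metric space is Gromov hyperbolic if each side of each geodesic triangle lies within a fixed distance of the union of the other two. We use this notion only through the following result of Zimmer \cite[Theorem~1.5 and Remark~1.2]{Z2}. It is stated there for holomorphic discs, which for convex domains is equivalent \cite[Section~2]{Z2}.

\begin{theorem}\label{zimmer}
The Kobayashi distance on a bounded convex domain $D\subset\mathbb C^n$ is Gromov hyperbolic if and only if the following holds. Whenever a convex domain $\Omega$ containing no complex affine line is a local Hausdorff limit of images of $D$ under complex affine automorphisms, $\partial\Omega$ contains no non-trivial complex affine disc.
\end{theorem}

For a convex domain $\Omega$ and $z\in\Omega$ let
\[
p_\Omega(z,v):=\inf\{r>0:\ z+\overline{\mathbb D}\,v/r\subset\Omega\}.
\]
This seminorm is affinely invariant, and it is a norm exactly when $\Omega$ contains no complex affine line. If $\Omega_k\to\Omega$ in the local Hausdorff sense, then compact subsets of $\Omega$ eventually lie in $\Omega_k$, and limits of points of $\overline{\Omega_k}$ lie in $\overline\Omega$. Hence $p_{\Omega_k}(z,v)\to p_\Omega(z,v)$. For $p:=p_{B_X}$ we have
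\[
p(z,v)\le1\iff\delta(z,v)\le1-\|z\|.
\]

\begin{proposition}\label{gromov}
$X$ is doubling if and only if the Kobayashi distance on $B_X$ is Gromov hyperbolic.
\end{proposition}

\begin{proof}
Let $X$ be $K$-doubling. We claim that for every $R\ge1$ there is $C_R$ such that, for $z,w\in B_X$ and $v\ne0$,
\begin{equation}\label{onedir}
p(z,w-z)\le R\ \text{ and }\ p(w,v)\le R\,p(z,v)\quad\Longrightarrow\quad p(w,\cdot)\le C_R\,p(z,\cdot).
\end{equation}
Put $\eps=1-\|z\|$ and $\eps'=1-\|w\|$, and let $\nu$ be the norm with unit ball $\{h:\delta(w,h)\le\eps\}$. By Lemma~\ref{basic}, $\delta(z,w-z)$ and $\delta(w,z-w)$ are at most $2K^2R^q\eps$. Part (ii) of that lemma then gives $C^{-1}p(z,\cdot)\le\nu\le Cp(z,\cdot)$ with $C=C(K,R)\ge1$. Normalize $v$ by $p(w,v)=1$, so that $\delta(w,v)=\eps'$ and $\nu(CRv)\ge1$. Then
\[
\eps\le\delta(w,CRv)\le K(CR)^q\eps'.
\]
By convexity $p(w,\cdot)\le K(CR)^q\nu$, which proves \eqref{onedir}.

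Every limit $\Omega$ as in Theorem~\ref{zimmer} inherits \eqref{onedir}, with the constant $C_{R+1}$. Suppose that $b+\overline{\mathbb D}v\subset\partial\Omega$ with $v\neq0$. Fix $z\in\Omega$ and put $w_s=b+s(z-b)$ for $0<s\le\frac12$. Then $p_\Omega(z,w_s-z)$ is bounded, and $p_\Omega(w_s,v)\le2$ by convexity. But $p_\Omega(w_s,z-b)\ge1/s$, which contradicts \eqref{onedir} as $s\to0$. So $B_X$ is Gromov hyperbolic.

Now suppose that $X$ is not doubling. For $k\ge2$ choose $x_k,v_k$ with $\eps_k:=\delta(x_k,2v_k)>k\,\delta(x_k,v_k)$, scaled so that $\|x_k\|+\eps_k=1$. Necessarily $x_k\ne0$. With $u_k:=\eps_kx_k/\|x_k\|$ we have
\[
p(x_k,u_k)=1,\qquad p(x_k,v_k)=\tfrac12,\qquad x_k+u_k\in S_X,
\]
and the disc $x_k+(1-\frac1k)u_k+\overline{\mathbb D}v_k$ lies in $\overline{B_X}$. By John's theorem there are linear maps $T_k$ with $\|T_kh\|_2\le p(x_k,h)\le\sqrt n\,\|T_kh\|_2$. The domains $T_k(B_X-x_k)$ contain a fixed ball about $0$. By Blaschke's selection theorem a subsequence converges to a convex domain $\Omega$, and $p_\Omega(0,\cdot)\ge\|\cdot\|_2$. We may assume that $T_ku_k\to b\in\partial\Omega$ and $T_kv_k\to v\ne0$. The disc $b+\overline{\mathbb D}v$ lies in $\overline\Omega$ and has its centre on the boundary, so by convexity it lies in $\partial\Omega$. By Theorem~\ref{zimmer}, $B_X$ is not Gromov hyperbolic.
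\end{proof}

\section{Projection constants}\label{constants}

We can now state the main result in full.

\begin{theorem}\label{main}
For a complex normed space $X$ of finite dimension $n\ge2$ the following are equivalent:
\begin{itemize}
\item[(i)] $\sup_d\la\big(\Pd(X)\big)<\infty$;
\item[(ii)] $\sup_d\gl\big(\Pd(X)\big)<\infty$;
\item[(iii)] $X$ is doubling;
\item[(iv)] the Kobayashi distance on $B_X$ is Gromov hyperbolic.
\end{itemize}
More precisely, if $X$ is $K$-doubling, then
\begin{equation}\label{upper}
\la\big(\Pd(X)\big)\le C(n,K),\qquad d\in\mathbb N,
\end{equation}
and there is an absolute constant $c>0$ such that, for all $X$ and $d$,
\begin{equation}\label{lower}
\la\big(\Pd(X)\big)\ge c\log M_d(X),\qquad \gl\big(\Pd(X)\big)\ge c\sqrt{\log M_d(X)}.
\end{equation}
\end{theorem}

The next three subsections establish \eqref{upper} and \eqref{lower}. The proof is completed in Section~\ref{proofmain}.

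\subsection{Reproducing formulas}
Let $\mathbb P$ be the projective space of $X$; it has complex dimension $N=n-1$. Let $\mathcal Q$ be the quotient of $\{(y,\xi)\in X\times X^*:\xi(y)=1\}$ by the action $(y,\xi)\mapsto(cy,\xi/c)$ of $\mathbb C\setminus\{0\}$. This is the complex manifold of rank one projections on $X$, of dimension $2N$. In dual coordinates put
\[
\omega:=\dd\Big(\sum_i\xi_i\,\dd y_i\Big)=\sum_i\dd\xi_i\wedge\dd y_i .
\]
This form is invariant under the action, and its contraction with the generator of the action is $-\dd(\xi(y))=0$. It therefore descends to a holomorphic $2$-form on $\mathcal Q$.

By a \emph{section} we mean a smooth map $y\mapsto\xi_y$ from $X\setminus\{0\}$ to $X^*$ with $\xi_y(y)=1$ and $\xi_{cy}=\xi_y/c$. It induces a map $\mathbb P\to\mathcal Q$, and $\omega_\xi$ denotes the pull-back of $\omega$. The following is a homogeneous version of the Cauchy--Fantappi\`e--Leray formula.

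\begin{lemma}\label{leray}
There is a constant $\kappa_n\ne0$ such that, for every section $\xi$ and every $P\in\Pd(X)$,
\[
P(x)=\frac1{\kappa_n}\binom{N+d}{d}\int_{\mathbb P}P(y)\,\xi_y(x)^d\,\omega_\xi^N,\qquad x\in X .
\]
\end{lemma}

\begin{proof}
The form $P(y)\xi(x)^d\omega^N$ is well defined on $\mathcal Q$. It is holomorphic of top degree, hence closed. Any two sections are homotopic through their convex combinations. So by Stokes' theorem the integral is the same for all sections.

Take $\xi_y(x)=\langle x,y\rangle/\|y\|_2^2$. Then $\omega_\xi=\overline\partial\partial\log\|y\|_2^2$ is a non-zero multiple of the Fubini--Study form. With $\kappa_n=\int_{\mathbb P}\omega_\xi^N$, the claim becomes the classical identity
\[
P(x)=\binom{N+d}{d}\int P(y)\langle x,y\rangle^d\,d\sigma(y),
\]
where $\sigma$ is the normalized measure on the Euclidean sphere \cite{RW}.
\end{proof}

\subsection{Averaging over sections}

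\begin{proof}[Proof of \eqref{upper}]
We use Section~\ref{local} with $\eps=1/d$. The letter $C$ denotes constants depending only on $n$ and $K$. By the Kadets--Snobar theorem we may assume that $d$ is larger than any such constant.

\smallskip
\emph{Step 1: a partition of unity.} Choose a maximal family $(a_j)$ in $S_X$ with $\rho(a_i,a_j)>\eps$ for $i\ne j$. It is finite by Lemma~\ref{quasi}(iv). Write $|\cdot|_j$ and $H_j$ for $|\cdot|_{a_j}$ and $H_{a_j}$, and define compact subsets of $\mathbb P$ by
\[
U_j(r):=\{[a_j+u]:\ u\in H_j,\ |u|_j\le r\}.
\]
By maximality and Lemma~\ref{quasi}(i), each $y\in S_X$ satisfies $\rho(a_j,y)\le2K\eps$ for some $j$. Part (iii) of that lemma gives $|a_j^*(y)|\ge\frac12$ and $|y-a_j^*(y)a_j|_j\le4K$. Hence the sets $U_j(8K)$ cover $\mathbb P$.

By mollification, choose a smooth function $H_j\to[0,1]$ which equals $1$ for $|u|_j\le8K$, vanishes for $|u|_j\ge9K$, and is $1$-Lipschitz for $|\cdot|_j$. Substituting $u=y/a_j^*(y)-a_j$ gives a smooth function $\chi_j$ on $\mathbb P$, supported in $U_j(9K)$. Put $\varphi_j:=\chi_j/\sum_l\chi_l$, and note that the denominator is at least $1$.

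\smallskip
\emph{Step 2: a random section.} Let $\eta_{j0}:=a_j^*$, and let $\eta_{j1},\dots,\eta_{jN}\in\mathcal C_{a_j}$ be given by Lemma~\ref{cap}. Fix a smooth probability density $\psi$ with compact support in $(0,1/N)$. Let the $t_{ji}$, for all $j$ and $1\le i\le N$, be independent random variables with density $\psi$, and put $t_{j0}:=1-\sum_{i\ge1}t_{ji}\ge0$. Then
\[
\xi^t_y:=\sum_l\sum_{i=0}^N\varphi_l(y)\,t_{li}\,\frac{\eta_{li}}{\eta_{li}(y)}
\]
is a section; we check in Step 3 that $\eta_{li}$ has no zero on $U_l(9K)$. Since the forms $\dd\eta_{li}/\eta_{li}$ are closed, the associated $2$-form is
\begin{equation}\label{omegat}
\omega_t=\sum_l\sum_{i=0}^Nt_{li}\,\dd\varphi_l\wedge\frac{\dd\eta_{li}}{\eta_{li}} .
\end{equation}
For $f\in C(S_X)$ let
\[
\widetilde f(y):=\frac{\|y\|^d}{2\pi}\int_0^{2\pi}e^{-id\theta}f\big(e^{i\theta}y/\|y\|\big)\,d\theta .
\]
Then $\widetilde f(cy)=c^d\widetilde f(y)$ and $|\widetilde f(y)|\le\|f\|_\infty\|y\|^d$, and $\widetilde P=P$ for $P\in\Pd(X)$. By Lemma~\ref{leray},
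\[
\mathbf Pf(x):=\frac1{\kappa_n}\binom{N+d}{d}\,\mathbb E\int_{\mathbb P}\widetilde f(y)\,\xi^t_y(x)^d\,\omega_t^N
\]
defines a projection of $C(S_X)$ onto $\Pd(X)$. We show that $\|\mathbf P\|\le C$.

\smallskip
\emph{Step 3: estimates in one chart.} If $y=a_l+u$ with $u\in H_l$ and $|u|_l\le9K$, then \eqref{gauge} and Lemmas~\ref{cap} and~\ref{quasi}(iii) give
\begin{equation}\label{cell}
1\le\|y\|\le1+C\eps,\qquad|\eta_{li}(y)|\ge(1-C\eps)\|y\|,\qquad\rho(a_l,y/\|y\|)\le C\eps .
\end{equation}
The last two inequalities depend only on $[y]$.

Now fix $j$ and $y=a_j+u$ with $u\in H_j$, $|u|_j\le8K$. Call $l$ \emph{active} if $[y]\in U_l(9K)$. For the other indices $\chi_l$ vanishes near $[y]$. By \eqref{cell} and Lemma~\ref{quasi}(i), active indices satisfy $\rho(a_j,a_l)\le C\eps$. Hence there are at most $C$ of them, and $|\cdot|_l\le C|\cdot|_j$ for each. It follows that
\begin{equation}\label{size}
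\|\xi^t_y\|\le1+C\eps,\qquad\Big|\frac{\eta_{li}(h)}{\eta_{li}(y)}\Big|\le C\eps|h|_j\quad(h\in X,\ l\text{ active}).
\end{equation}
The derivative of $y\mapsto y/a_l^*(y)$ in the direction $h$ is
\[
\frac{h}{a_l^*(y)}-\frac{a_l^*(h)}{a_l^*(y)^2}\,y .
\]
Since $|y|_l\le2/\eps$, its $|\cdot|_l$-norm is at most $C|h|_j$ for active $l$. Therefore $|\dd\varphi_l(h)|\le C|h|_j$ at $y$.

Introduce real coordinates on $H_j$ by an Auerbach basis for $|\cdot|_j$. The set $\{|u|_j\le8K\}$ then has volume at most $C$. By \eqref{omegat}, \eqref{size} and the bound for $\dd\varphi_l$, on this set
\[
\omega_t^N=\eps^NJ_t(u)\,du .
\]
Here, for each $u$, $J_t(u)$ is a polynomial of degree at most $N$ in at most $C$ of the variables $t_{li}$, with coefficients bounded by $C$. Since $\binom{N+d}d\eps^N\le C$ and $\|y\|^d\le C$, we obtain for $x\in S_X$
\begin{equation}\label{schur}
|\mathbf Pf(x)|\le C\|f\|_\infty\sum_j\sup_{|u|_j\le8K}|I_j(x,u)|,\qquad I_j(x,u):=\mathbb E\big[\xi^t_y(x)^dJ_t(u)\big].
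\end{equation}

\smallskip
\emph{Step 4: decay of the averaged kernel.} Put $v:=x-a_j^*(x)a_j$ and $k:=\lceil(4n+1)q\rceil$. We claim that
\begin{equation}\label{decay}
|I_j(x,u)|\le C(1+|v|_j)^{-k}.
\end{equation}
By \eqref{size} we have $|I_j(x,u)|\le C$, so we may assume that $|v|_j\ge16K$. The vector $x-a_j^*(x)y=v-a_j^*(x)u$ lies in $H_j$, and its $|\cdot|_j$-norm is at least $|v|_j/2$. By Lemma~\ref{cap} there is $i\ge1$ with
\[
\big|\eta_{ji}\big(x-a_j^*(x)y\big)\big|\ge\frac{\eps|v|_j}{2N}.
\]
Freeze all the independent variables except $s:=t_{ji}$. Then $\xi^t_y(x)=\alpha+\beta s$. Because $a_j^*(y)=1$,
\[
\beta=\varphi_j(y)\Big(\frac{\eta_{ji}(x)}{\eta_{ji}(y)}-a_j^*(x)\Big)=\varphi_j(y)\,\frac{\eta_{ji}\big(x-a_j^*(x)y\big)}{\eta_{ji}(y)} .
\]
Since $\chi_j(y)=1$, we have $\varphi_j(y)\ge1/C$, and so $d|\beta|\ge|v|_j/C$. Put $F(s):=\psi(s)J_t(u)$. Integrating by parts $k$ times,
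\[
\int(\alpha+\beta s)^dF(s)\,ds=\frac{(-\beta)^{-k}}{(d+1)\cdots(d+k)}\int(\alpha+\beta s)^{d+k}F^{(k)}(s)\,ds .
\]
On the support of $\psi$ we have $|F^{(k)}|\le C$ and $|\alpha+\beta s|\le1+C/d$. Averaging over the frozen variables proves \eqref{decay}.

\smallskip
\emph{Step 5: summation.} By Lemma~\ref{quasi}(i), (iii) and \eqref{gauge}, $\rho(x,a_j)\le C\eps(1+|v|_j)^q$. So the sum in \eqref{schur} is at most
\[
C\sum_j\big(1+\rho(x,a_j)/\eps\big)^{-4n-1}\le C\sum_{r\ge0}2^{4nr}\,2^{-(4n+1)r}\le C,
\]
where we used Lemma~\ref{quasi}(iv) with $R=2^r$.
\end{proof}

\subsection{Almost flat discs}
We need some known facts. For $F\in H^1(\mathbb T)$, the inequalities of Hardy and Paley read
\[
\sum_{k\ge0}\frac{|\widehat F(k)|}{k+1}\le\pi\|F\|_1,\qquad\Big(\sum_{k\ge0}|\widehat F(2^k)|^2\Big)^{1/2}\le2\|F\|_1 .
\]
There is an absolute constant $C_0$ such that $\pi_2(T)\le C_0\|T\|$ for every operator $T$ from an $L_1$-space into $\ell_2$ (Grothendieck), and for every operator $T$ from the disc algebra $A(\mathbb D)$ into an $L_1$-space (Bourgain \cite{Bo}).

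Finally, if $Z$ is finite dimensional and $w=(w_\ell)\colon Z\to\ell_1^m$, then
\begin{equation}\label{nuclear}
\sum_\ell\|w_\ell\|\le\la(Z)\,\pi_1(w).
\end{equation}
Indeed, let $Q$ be a projection of $\ell_\infty(\Gamma)$ onto $Z$. For every finite partition $(\Gamma_i)$ of $\Gamma$ we have $\sum_{\ell,i}|w_\ell Q\mathbf 1_{\Gamma_i}|\le\pi_1(w)\|Q\|$. The supremum of the left side over all partitions is $\sum_\ell\|w_\ell Q\|\ge\sum_\ell\|w_\ell\|$.

\begin{proof}[Proof of \eqref{lower}]
Put $Z=\Pd(X)$ and $M=M_d(X)$. Since $\la(Z)$ and $\gl(Z)$ are at least $1$, we may assume that $M$ exceeds a large absolute constant. In particular $d\ge2$.

Take $x,v,\xi$ attaining the maximum that defines $M$, with $\xi(x)\ge0$, and let $x^*$ be a norming functional for $x$. By \eqref{dual}, $|x^*(v)|\le1/d$. Let $u$ be a unimodular multiple of $v-x^*(v)x$ with $\xi(u)\ge0$. Then
\[
x^*(u)=0,\qquad\delta(x,u)\le\frac2d,\qquad\xi(u)\ge\frac{M-1}d,
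\]
and $s:=\xi(x)+\xi(u)$ lies in $[1-\frac1d,2]$. Put $p:=\xi(u)/s\in(0,1]$ and $L:=\lfloor\sqrt{dp/2}\rfloor$, so that $L\ge\sqrt M/3$.

The restriction operator $R\colon Z\to A(\mathbb D)$, $RP(\zeta):=P(x+\zeta u)$, has norm at most $e^2$. For $0\le k\le d$ the polynomial $P_k:=\xi^k(x^*)^{d-k}$ has norm at most one, and
\[
RP_k(\zeta)=s^k(1-p+p\zeta)^k,\qquad s^k\ge\tfrac14 .
\]
Consider the shifted Fej\'er kernel
\[
g(\zeta):=\sum_{|j|\le6L}\Big(1-\frac{|j|}{6L}\Big)\zeta^{6L+j},\qquad\|g\|_1=1 .
\]
The operator $P\mapsto g\cdot RP$ from $Z$ into $H^1$ has $1$-summing norm at most $e^2$. For $0\le\ell\le L^2$, let $w_\ell(P)$ be the Taylor coefficient of $g\cdot RP$ of index $6L+\ell$, and put $k(\ell):=\lfloor\ell/p\rfloor\le d/2$.

A binomial random variable $Y$ with parameters $k(\ell)$ and $p$ has mean in $[\ell-1,\ell]$ and variance at most $L^2$. By Chebyshev's inequality, $|Y-\ell|\le3L$ with probability at least $\frac34$. Hence
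\begin{equation}\label{diag}
w_\ell(P_{k(\ell)})=s^{k(\ell)}\,\mathbb E\Big(1-\frac{|Y-\ell|}{6L}\Big)_+\ge\frac3{32}.
\end{equation}
Hardy's inequality and \eqref{nuclear} now give
\[
\pi e^2\la(Z)\ge\sum_{\ell=0}^{L^2}\frac{\|w_\ell\|}{6L+\ell+1}\ge\frac3{32}\log\frac L7,
\]
which is the first estimate.

For the second, let $J$ be the set of those $\ell\le L^2$ for which $6L+\ell$ is a power of $2$. Then $|J|\ge\log_2(L/12)$. By Paley's inequality, $w:=(w_\ell)_{\ell\in J}\colon Z\to\ell_2(J)$ satisfies $\pi_1(w)\le2e^2$. Define $T\colon\ell_2(J)\to A(\mathbb D)$ and $V\colon A(\mathbb D)\to Z$ by
\[
Te_\ell:=\zeta^{k(\ell)},\qquad Vf:=\sum_{k=0}^d\Big(1-\frac k{d+1}\Big)\widehat f(k)\,P_k .
\]
Clearly $\|T\|\le|J|^{1/2}$. Also $\|V\|\le1$, by Fej\'er's theorem and the maximum principle on the bidisc. If $w=\beta\alpha$ is a factorization through an $L_1$-space, then \eqref{diag} and trace duality for $\pi_2$ yield
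\[
\frac3{64}|J|\le\tr(wVT)\le\pi_2(\beta)\,\pi_2(\alpha V)\,\|T\|\le C_0^2\,\|\alpha\|\,\|\beta\|\,|J|^{1/2}.
\]
So $\gl(Z)$ is at least an absolute multiple of $|J|^{1/2}$.
\end{proof}

\subsection{Proof of the main result}\label{proofmain}

\begin{proof}[Proof of Theorem~\ref{main}]
A $1$-summing operator $w$ on a space $C(T)$ factors through an $L_1$-space with constant $\pi_1(w)$, by Pietsch's theorem. Hence $\gl(Z)\le\la(Z)$, and (i) implies (ii). If (ii) holds, then $\sup_dM_d(X)<\infty$ by \eqref{lower}, and Lemma~\ref{index} gives (iii). By \eqref{upper}, (iii) implies (i). The equivalence of (iii) and (iv) is Proposition~\ref{gromov}.
\end{proof}

\begin{remark}
Taking $x=e_1$, $v=e_2$ and $\xi=e_2^*$ shows that $M_d(\ell_\infty^2)\ge d$. By \eqref{bidisc}, the first estimate in \eqref{lower} therefore cannot be improved in order.
\end{remark}

\subsection{The special case of unitarily invariant norms}
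Let $E$ be $\mathbb C^m$ with a symmetric norm, that is, a norm invariant under permutations of the coordinates and under their multiplication by unimodular scalars. Let $\mathcal S_E$ be the space of $m\times m$ matrices, normed by the $E$-norm of their singular values.

\begin{theorem}\label{ideals}
$\mathcal S_E$ has the Ryll--Wojtaszczyk property if and only if $E$ has it. Moreover, for $1\le p<\infty$, every $n$-dimensional subspace $X$ of the Schatten class $\mathcal S_p$ or of an $L_p$-space satisfies
\[
\sup_d\la\big(\Pd(X)\big)\le C(n,p).
\]
\end{theorem}

The proof passes through the following inequality for unit vectors $x,y$ with norming functionals $x^*,y^*$:
\begin{equation}\label{QS}
1-\re y^*(x)\le Q\big(1-\re x^*(y)\big).
\end{equation}
It is a form of Benoist's quasisymmetric convexity \cite{Be}. For a real space put $\delta^{\mathbb R}(x,v):=\max_\pm\|x\pm v\|-\|x\|$.

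\begin{lemma}\label{qs}
\begin{itemize}
\item[(i)] If a real normed space satisfies $\delta^{\mathbb R}(x,2v)\le Q\,\delta^{\mathbb R}(x,v)$ for all $x,v$, then \eqref{QS} holds for all choices of norming functionals.
\item[(ii)] If a complex normed space satisfies \eqref{QS} for some choice $x\mapsto x^*$ of norming functionals, then it is $2^{2Q+1}$-doubling.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $z=(x+y)/2$ and $v=(y-x)/2$. Then
\begin{align*}
\delta^{\mathbb R}(z,v)&=1-\|z\|\le\tfrac12\big(1-x^*(y)\big),\\
\delta^{\mathbb R}(z,2v)&\ge y^*(y+v)-1=\tfrac12\big(1-y^*(x)\big).
\end{align*}

(ii) Let $\|x\|=1$, and let $r>0$ be a point where $g(r):=\delta(x,rv)$ is differentiable. Write $x+\zeta rv=(1+g(r))y$ with $|\zeta|=1$ and $\|y\|=1$. The affine function $t\mapsto\re y^*(x+\zeta tv)-1$ supports $g$ at $r$, so
\[
rg'(r)=g(r)+1-\re y^*(x).
\]
By \eqref{dual}, $\re x^*(y)\ge(1-g(r))/(1+g(r))\ge1-2g(r)$. Thus $rg'(r)\le(2Q+1)g(r)$, and we conclude as in Lemma~\ref{index}.
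\end{proof}

We also use that a bounded holomorphic function $f=\sum_kf_kz^k$ on $\mathbb D$, with values in a finite dimensional normed space, satisfies
\begin{equation}\label{fejer}
\|f_0\|+\delta(f_0,f_k/2)\le\sup_{\mathbb D}\|f\|,\qquad k\ge1 .
\end{equation}
Indeed, for $|\zeta|\le1$ the vector $f_0+\zeta f_k/2$ is the mean of $f$ over $\mathbb T$ against the probability density $1+\re(\zeta\overline z^k)$.

\begin{proof}[Proof of Theorem~\ref{ideals}]
Doubling passes to subspaces, and $E$ is the diagonal of $\mathcal S_E$. By Theorem~\ref{main}, the first assertion follows once we show that $\mathcal S_E$ is doubling whenever $E$ is $K$-doubling. Let $G$ be the $2$-convexification of $E$, with the symmetric norm $\|x\|_G=\big\||x|^2\big\|_E^{1/2}$.

\smallskip
\emph{Step 1: the real part of $G$ satisfies \eqref{QS} with $Q=K^4$.} Let $x,h\in\mathbb R^m$ with $\|x\|_G=1$. Put $g(r):=\delta_G^{\mathbb R}(x,rh)$ and $f(\zeta):=(x+\zeta h)^2$, with products taken coordinatewise. For $|\zeta|=r$, the vector $|f(\zeta)|$ is a convex combination of $(x+rh)^2$ and $(x-rh)^2$. Hence
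\[
\gamma(r):=\max_{|\zeta|\le r}\|f(\zeta)\|_E-1=g(r)\big(2+g(r)\big).
\]
By \eqref{fejer}, $\delta_E(x^2,xh)$ and $\delta_E(x^2,h^2/2)$ are at most $\gamma(1)$. Therefore
\[
\gamma(2)\le\tfrac12\delta_E(x^2,8xh)+\tfrac12\delta_E(x^2,8h^2)\le K^4\gamma(1).
\]
So $g(2)\le K^4g(1)$, and Lemma~\ref{qs}(i) applies.

\smallskip
\emph{Step 2: $\mathcal S_G$ satisfies \eqref{QS} with the same $Q$.} For each unit vector $A$ of $\mathcal S_G$ fix a singular value decomposition $A=UD_sV$, where $D_s$ is the diagonal matrix with entries $s\in\mathbb R^m$. Fix also a norming functional $\sigma\in\mathbb R^m$ for $s$ in $G$. Then $\phi_A(Y):=\tr(D_\sigma U^*YV^*)$ is a norming functional for $A$. If $B=U'D_tV'$ and $\tau$ are the data of a second unit vector, then
\[
\re\phi_A(B)=\sum_{i,j}c_{ij}\sigma_it_j,\qquad\re\phi_B(A)=\sum_{i,j}c_{ij}s_i\tau_j,
\]
with the same matrix $c_{ij}=\re\big[(U^*U')_{ij}(V'V^*)_{ji}\big]$. The rows and columns of this matrix have $\ell_1$-norm at most one. By Birkhoff's theorem it is thus a convex combination of signed permutation matrices $\Pi$. Since $\Pi\tau$ norms $\Pi t$, we have
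\[
1-\langle s,\Pi\tau\rangle\le Q\big(1-\langle\sigma,\Pi t\rangle\big)
\]
for each $\Pi$, and averaging gives \eqref{QS}. By Lemma~\ref{qs}(ii), $\mathcal S_G$ is $L$-doubling with $L=2^{2Q+1}$.

\smallskip
\emph{Step 3: from $\mathcal S_G$ to $\mathcal S_E$.} We factor analytic matrix functions, as Haagerup and Pisier did in their study of complex convexity of the trace class \cite{HP}. Let $\|A\|_{\mathcal S_E}=1$ and $\eps>\delta(A,B)$. We show that $\delta(A,2B)\le(2+L^3)^2\eps$. If $\eps\ge1$, then $\delta(A,2B)\le2\|B\|\le4\eps$. So let $\eps<1$.

Put $F(\zeta)=A+\zeta B$. Choose $\eta>0$ so small that $W:=|F|+\eta I$ has $\mathcal S_E$-norm at most $1+\eps$ on $\mathbb T$. By the Wiener--Masani theorem \cite{WM}, a bounded matrix function $W\ge\eta I$ on $\mathbb T$ equals $\Psi^*\Psi$ almost everywhere, with $\Psi$ and $\Psi^{-1}$ bounded and holomorphic in $\mathbb D$. Put $\Phi:=F\Psi^{-1}$. Then $\Phi\Phi^*=FW^{-1}F^*\le|F^*|$ on $\mathbb T$. Thus $F=\Phi\Psi$, and both factors are bounded by $(1+\eps)^{1/2}$ in $\mathcal S_G$.

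We have $A=\Phi_0\Psi_0$ and $B=\Phi_0\Psi_1+\Phi_1\Psi_0$ in terms of Taylor coefficients. H\"older's inequality $\|YY'\|_{\mathcal S_E}\le\|Y\|_{\mathcal S_G}\|Y'\|_{\mathcal S_G}$ \cite[IV.2]{Bh} gives $\|\Phi_0\|_{\mathcal S_G}\ge(1+\eps)^{-1/2}$. By \eqref{fejer}, $\delta_{\mathcal S_G}(\Phi_0,\Phi_1/2)\le\eps$, and so
\[
\|\Phi_0+4\zeta\Phi_1\|_{\mathcal S_G}\le1+(1+L^3)\eps,\qquad|\zeta|\le1 .
\]
The same holds for $\Psi$. The first two Taylor coefficients of $(\Phi_0+4\zeta\Phi_1)(\Psi_0+4\zeta\Psi_1)$ are $A$ and $4B$. Using \eqref{fejer} once more,
\[
\delta(A,2B)\le\big(1+(1+L^3)\eps\big)^2-1\le(2+L^3)^2\eps .
\]

\smallskip
\emph{Step 4: Schatten classes.} If $E=\ell_p^m$, then $G=\ell_r^m$ with $r=2p\ge2$. For real unit vectors $x,y$, Taylor's formula gives
\[
1-x^*(y)=(r-1)\sum_i(y_i-x_i)^2\int_0^1(1-\theta)\,|x_i+\theta(y_i-x_i)|^{r-2}\,d\theta .
\]
By homogeneity and compactness, the integral is comparable to $(|x_i|+|y_i|)^{r-2}$, with constants depending only on $r$. This expression is symmetric in $x$ and $y$, so \eqref{QS} holds with $Q=Q(p)$. By Steps 2 and 3, the spaces $\mathcal S_p(m)$, and with them $\ell_p^m$, are doubling with a constant independent of $m$. By density the same inequality holds in $\mathcal S_p$ and in $L_p$. Now apply \eqref{upper}.
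\end{proof}

For the trace class itself, an average over the unitary group gives an explicit constant.

\begin{proposition}
For all $m$ and $d$,
\[
\la\big(\Pd(\mathcal S_1(m))\big)\le\la\big(\Pd(\ell_2^{m^2})\big)^2\le4^{m^2-1}.
\]
\end{proposition}

\begin{proof}
Let $Z$ be the space of polynomials $F(Y,Y')$ on $\mathcal S_2(m)\times\mathcal S_2(m)$ which are $d$-homogeneous in each variable, with the supremum norm on the product of the spheres. The tensor square of a minimal projection shows that $\la(Z)\le\la(\Pd(\ell_2^{m^2}))^2$.

The closed unit ball of $\mathcal S_1(m)$ consists of the products of two elements of the closed unit ball of $\mathcal S_2(m)$. So $P\mapsto P(YY')$ embeds $\Pd(\mathcal S_1(m))$ isometrically into $Z$. The map
\[
F\longmapsto\int_{\mathcal U_m}F(YU,U^{-1}Y')\,dU
\]
is a norm one projection of $Z$ onto the $\mathcal U_m$-invariant polynomials. By analyticity these are $GL_m$-invariant. By the first fundamental theorem of invariant theory \cite{We}, they are exactly the polynomials $P(YY')$. The last inequality is \eqref{RW}.
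\end{proof}

\subsection{Further consequences and examples}
The first consequence is that the Ryll--Wojtaszczyk property is decided in dimension two.

\begin{corollary}
The Ryll--Wojtaszczyk property passes to subspaces. A space $X$ has it if and only if $\la(\Pd(Y))$ is bounded uniformly over all $d$ and all two-dimensional subspaces $Y$ of $X$.
\end{corollary}

\begin{proof}
Inequality \eqref{doubling} involves only two vectors. By \eqref{upper}, \eqref{lower} and Lemma~\ref{index}, the best doubling constant of $Y$ and $\sup_d\la(\Pd(Y))$ are each bounded by a function of the other.
\end{proof}

A smoothly bounded convex domain is Gromov hyperbolic exactly when its boundary has finite type in the sense of D'Angelo \cite{Z1}. Theorem~\ref{main} thus gives the following.

\begin{corollary}
If the norm of $X$ is of class $C^\infty$ away from $0$, then $X$ has the Ryll--Wojtaszczyk property if and only if $S_X$ has finite type.
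\end{corollary}

For semialgebraic norms there is no growth rate between \eqref{RW} and \eqref{bidisc}.

\begin{corollary}\label{gap}
If $B_X$ is a semialgebraic subset of $\mathbb R^{2n}$, then either $\la(\Pd(X))$ is bounded, or $\la(\Pd(X))\ge c_X\log d$ for some $c_X>0$ and all $d$.
\end{corollary}

\begin{proof}
The definition of $M_d(X)$ makes sense for real $d\ge1$. By the Tarski--Seidenberg theorem it defines a semialgebraic function of $d$. This function is therefore asymptotic to a positive multiple of $d^\alpha$ for some $\alpha\ge0$. If $\alpha=0$, apply Lemma~\ref{index} and \eqref{upper}. Otherwise apply \eqref{lower}.
\end{proof}

The trace class shows that neither smoothness nor strict convexity is necessary for the Ryll--Wojtaszczyk property. Our last example shows that uniform convexity of power type $2$ is not sufficient. Let $X$ be $\mathbb C^2$ with
\[
\|z\|^2=\|z\|_2^2+\|z\|_\infty^2 .
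\]
For small $s>0$ put $x=(1,1-s)$ and $v=\frac s3(1-s,-2)$. On the disc $x+\overline{\mathbb D}v$ we have $|z_1|\ge|z_2|$. There the norm equals the Hilbert norm $(2|z_1|^2+|z_2|^2)^{1/2}$, for which $v$ is orthogonal to $x$. Hence $\delta(x,v)=O(s^2)$. At $z=x-2v$, however, $|z_2|^2-|z_1|^2=2s+O(s^2)$, so $\delta(x,2v)\ge cs$. Thus $X$ is not doubling, and by Corollary~\ref{gap} the projection constant of $\Pd(X)$ grows at least like $\log d$.

\end{document}
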